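\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{re}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\mm}{\mathfrak m}

\begin{document}
\title{\bf The optimal stability threshold for the 3D rotating Boussinesq equations near Couette flow with vertical stratification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We study the rotating Boussinesq equations on $\T\times\R\times\T$ near the Couette flow $(y,0,0)$ and the temperature $1+\alpha^2z$, with Coriolis parameter $\beta$ and viscosity $\nu$. Let $B_\beta=\beta(\beta-1)$. For all $B_\beta>0$ with $B_\beta\ne\alpha^2$, we prove stability for sufficiently smooth integrable perturbations of size $\delta\nu^{7/12}$. For almost every ratio $B_\beta/\alpha^2$, size $\delta\nu^{5/9}$ in a Sobolev norm suffices. The best previous exponent was $2/3$, up to a logarithm and for $B_\beta>1/4$. Both of our exponents are optimal. Whenever $\alpha^2>4B_\beta$, some perturbations of size $\nu^{5/9}|\log\nu|$ reach size one in a weaker Sobolev norm. For a set of ratios dense in $(0,1/8)$, this already happens at size $\nu^{7/12}|\log\nu|$. The two exponents correspond to the two orders of tangency with which the shear can carry a wave triad through resonance.

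\tableofcontents

\section{Introduction}

The subject of this paper is the system
\begin{equation}
\begin{cases}
\p_tV+V\cdot\na V-\nu\Delta V+\na P+\beta\mathrm e_3\times V=\mathcal T\mathrm e_3,\\
\p_t\mathcal T+V\cdot\na\mathcal T-\nu\Delta\mathcal T=0,\qquad \na\cdot V=0,
\end{cases}
\end{equation}
for the velocity $V$ and temperature $\mathcal T$ of a rotating fluid. Here $(x_1,y,z)\in\T\times\R\times\T$, $\T=\R/2\pi\Z$, and $\nu=\mathbf{Re}^{-1}\in(0,1)$. Writing $V=(y,0,0)+u$ and $\mathcal T=1+\alpha^2z-\alpha\theta$ with $\alpha>0$, we obtain
\begin{equation}\label{pert}
\begin{cases}
(\p_t+y\p_{x_1}+u\cdot\na-\nu\Delta)u+\na p=\big((\beta-1)u^2,\,-\beta u^1,\,-\alpha\theta\big),\\
(\p_t+y\p_{x_1}+u\cdot\na-\nu\Delta)\theta=\alpha u^3,\qquad\na\cdot u=0.
\end{cases}
\end{equation}
Throughout the paper we assume
\begin{equation}\label{mu}
B_\beta:=\beta(\beta-1)>0,\qquad \mu:=B_\beta/\alpha^2\ne1 .
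\end{equation}

\subsection{Background and motivation}

The threshold problem asks for the smallest $\gamma$ such that perturbations of size $\nu^\gamma$ in a given norm remain controlled. For the Navier--Stokes equations on $\T\times\R\times\T$, Bedrossian, Germain and Masmoudi \cite{BGM} obtained $\gamma\le3/2$ in Sobolev spaces, and Wei and Zhang \cite{WZ} obtained $\gamma\le1$. A restoring force lowers the exponent. Coti Zelati, Del Zotto and Widmayer reached $11/12$ with stratification in $y$ \cite{CDW1} and $8/9$ with rotation \cite{CDW2}. Li, Sun, Wang, Wei and Zhang \cite{LSWWZ} improved the latter to $5/6$.

For \eqref{pert}, Huang, Luo, Sun and Xu \cite{HLSX} proved $\gamma\le14/15$ when $B_\beta>1/4$ and $\mu\neq1$. Their data are small in both $L^2$- and $L^1$-based Sobolev spaces, and $u^3,\theta$ have zero mean in $(x_1,z)$. For the same parameters, Huang, Luo, Sun, Wu and Xu \cite{HLSWX} recently proved stability for all data of size $\delta\nu^{2/3}(1+|\log\nu|)^{-1-a}$ in $H^5$, $a>0$. These two papers are the closest to ours. The role of potential vorticity in the linearized problem appears in Vanneste and Yavneh \cite{VY}. Yao \cite{Yao1,Yao2} used it to prove linear damping of both horizontal velocities, and in a nonlinear stability theorem without rotation. Del Zotto, Melzi and Xiang \cite{DMX} used potential vorticity and the absence of three-wave resonances for $1/4<\mu<4$ in a related inviscid planar system.

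These works leave open the optimal exponent for \eqref{pert}, and nonlinear stability for $0<B_\beta\le1/4$.

\subsection{Summary of main results}

Put $x=x_1-ty$, $Z=(U,\Theta)(t,x,y,z)=(u,\theta)(t,x_1,y,z)$ and $\na_L=(\p_x,\p_y-t\p_x,\p_z)$. The zero mode $Z_0$ is the average of $Z$ in $x$, and $Z_{\ne}=Z-Z_0$.

For $0<\mu<1/8$ define
\begin{equation}\label{slope}
\varsigma(\mu)=\max_{\sqrt\mu\le x\le1/2}\frac{\mathsf v(x)}{\mathsf v(1-x)},\qquad
\mathsf v(x)=\frac{(x^2-\mu)^{1/2}(1-x^2)^{3/2}}{x}.
\end{equation}
This function is analytic and $\varsigma'<0$ (Lemma \ref{curve}). Hence the set
\[
\mathcal E=\{\tfrac18\}\cup\{\mu\in(0,\tfrac18):\ \varsigma(\mu)\text{ is rational or a Liouville number}\}
\]
has measure zero, and the $\mu$ with $\varsigma(\mu)\in\mathbb Q$ are dense in $(0,1/8)$. Set
\[
\gamma=\tfrac59\quad\text{if }\mu\notin\mathcal E,\qquad\gamma=\tfrac7{12}\quad\text{if }\mu\in\mathcal E .
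\]

\begin{thm}[\textbf{Nonlinear stability}]\label{stab}
Assume \eqref{mu}. There is $N_0=N_0(\alpha,\beta)$ such that for every integer $N\ge N_0$ there are $\delta,C>0$, independent of $\nu\in(0,1)$, with the following property. If $\na\cdot u_\ini=0$ and
\begin{equation}\label{small}
\epsilon:=\|Z_\ini\|_{H^N}+\|(Z_\ini)_0\|_{L^1}\le\delta\nu^{\gamma},
\end{equation}
then \eqref{pert} has a unique global solution, which satisfies:

$(1)$ Global stability:
\begin{equation}\label{c1}
\|Z\|_{L^\infty H^{N-4}}+\nu^{\frac16}\|Z_{\ne}\|_{L^2H^{N-4}}+\nu^{\frac12}\|\na_LZ\|_{L^2H^{N-4}}\le C\epsilon .
\end{equation}

$(2)$ Enhanced dissipation and inviscid damping:
\begin{equation}\label{c2}
\|Z_{\ne}(t)\|_{H^{N-1}}+\la t\ra\|(U^1_{\ne},U^2_{\ne})(t)\|_{L^2}\le C\epsilon e^{-\nu^{1/3}t}.
\end{equation}
For every $\mu\in[1/4,4]\setminus\{1\}$, and for almost every other $\mu$, the $L^1$ norm can be omitted from \eqref{small}.
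\end{thm}

\begin{thm}[\textbf{Nonlinear instability}]\label{inst}
Let $0<\mu<1/4$ and $N\ge8$. Put $\gamma_*=7/12$ if $\mu<1/8$ and $\varsigma(\mu)\in\mathbb Q$, and $\gamma_*=5/9$ otherwise. For every sufficiently small $\nu$ there are smooth data, with $\na\cdot u_\ini=0$ and zero mean in $(x,z)$, such that
\[
\|Z_\ini\|_{H^N\cap W^{N,1}}\le C\nu^{\gamma_*}|\log\nu|
\qquad\text{and}\qquad
\|Z(t)\|_{H^{N/2+4}}\ge1\quad\text{for some }t\le C\nu^{-1/3}.
\]
Here $C$ depends only on $\alpha,\beta,N$.
\end{thm}

\begin{re}
The growth in Theorem \ref{inst} is measured in the moving frame, so it contradicts \eqref{c1} for large $N$. At high regularity, the exponent $14/15$ in \cite{HLSX} can therefore be replaced by $7/12$, and by no smaller number valid for all parameters. The threshold is exactly $5/9$ for all $\mu\in(1/8,1/4)$ and almost all $\mu\in(0,1/8)$. It is exactly $7/12$ when $\varsigma(\mu)$ is rational.
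\end{re}

\begin{re}
The index $N_0$ is large and is not computed, whereas \cite{HLSX,HLSWX} have explicit regularity assumptions. We prove no lower bound for $\mu\ge1/4$. If $\mu=1/8$ or $\varsigma(\mu)$ is a Liouville number, we only locate the threshold in $[5/9,7/12]$.
\end{re}

\subsection{Obstacles and strategies}

\paragraph{Difficulty 1: coupling between waves and the vortical mode.} The shear couples the three linear modes, and the vortical mode does not oscillate.

\paragraph{Strategy 1: potential vorticity.} We construct approximate spectral projections whose errors are integrable in time, uniformly in frequency, for every $B_\beta>0$. The vortical mode is estimated through Ertel's nonlinear potential vorticity.

\paragraph{Difficulty 2: resonances that move in time.} At time $T=\nu^{-1/3}$, a wave of amplitude $\epsilon$ has gradient $\epsilon T$. It couples pairs of waves with wave numbers of order $T$, whose frequencies drift on the time scale $T$. If the frequency mismatch vanishes to order $r$, the resonance lasts a time $T^{r/(r+1)}$. This suggests the condition $\epsilon T^{1+r/(r+1)}\ll1$, which gives $5/9$ for $r=2$ and $7/12$ for $r=3$.

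\paragraph{Strategy 2: Young integrals.} We estimate each triad in $p$-variation, following the use of Young integrals for oscillatory nonlinearities by Chouk and Gubinelli \cite{CG}. The problem then reduces to the contact between a plane curve and lines of rational slope. The number $\varsigma(\mu)$ is the slope of that curve at an inflection point. Theorem \ref{inst} realizes the classical triadic resonant instability \cite{DJOV} at a tangency.

\paragraph{Difficulty 3: the zero modes.} They live until time $\nu^{-1}$. Three resonant waves can have the same group velocity, and short waves move too slowly to escape from the vortical mode.

\paragraph{Strategy 3: frequency windows and short time intervals.} We show that the resonant critical points of the phase are nondegenerate, and we propagate a bound on the $L^2$ mass in short frequency intervals. Short waves are handled by an energy estimate on frequency-dependent time intervals, in the spirit of \cite{IKT}. Cancellation in the energy and transversality of group velocities are also used for the zero modes in \cite{HLSWX}.

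\medskip
Section \ref{s2} contains the tools and Section \ref{s3} the linear theory and the geometry of resonances. Theorems \ref{stab} and \ref{inst} are proved in Sections \ref{s4} and \ref{s5}.

\section{Preliminaries}\label{s2}

\subsection{Notation}

Implicit constants may depend on $\alpha,\beta$ and the regularity indices, but not on $\nu$. Constants $C$ occurring as exponents in Section \ref{s4} do not depend on the regularity indices. We write $T=\nu^{-1/3}$, $\rho=\sqrt\mu$, and
\[
\xi=(k,\eta,l),\qquad\zeta=(k,\eta-kt,l),\qquad\chi=\frac{|k|\,|k,l|}{|\zeta|^2},\qquad D(t,\xi)=\nu\int_0^t|\zeta|^2dt' .
\]
The function $\sqrt D$ is subadditive in $\xi$, and
\begin{equation}\label{elem}
\int_\R\frac{k^2}{|\zeta|^2}dt\le\int_\R\chi\,dt\le\pi,\qquad D\gtrsim\nu t\,(|\xi|^2+k^2t^2).
\end{equation}

Our symbols, resonance functions and sharp cutoffs are semialgebraic in time, frequency and the auxiliary parameters, all regarded as real variables. We use two standard facts \cite[Chapter 2]{BCR}.

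(S1) In a fixed semialgebraic family, subsets of a line consist of $O(1)$ intervals, and functions of one variable have $O(1)$ intervals of monotonicity.

(S2) A positive continuous semialgebraic function on a closed semialgebraic subset of $\R^d$ is bounded below by $c\la x\ra^{-C}$.

We also use that $|\{|F|\le\lambda\}|\lesssim(\lambda/d)^{1/j}$ on an interval where $|F^{(j)}|\ge d$.

\subsection{Functional spaces}

Fix $\vartheta=10^{-3}$ and $1/p=1/2+\vartheta$. Let $[a]_{p,J}$ be the $p$-variation of $a$ on an interval $J$, and $\|a\|_{V^p(J)}=\sup_J|a|+[a]_{p,J}$. This is an algebra norm. Since $p<2$, Young's inequality \cite{Young} holds:
\begin{equation}\label{young}
\Big[\int^t a\,dG\Big]_{p,J}\lesssim\|a\|_{V^p(J)}[G]_{p,J}.
\end{equation}

\begin{lem}\label{osc}
Let $|J|=\tau$, let $m,\Phi$ be as in {\rm(S1)} with $\Phi$ real and bounded, and let $G(t)=\int^tm\,e^{i\int\Phi}$.

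$(1)$ If $|m|\le\Lambda|\Phi|^{1/2}$, then $[G]_{p,J}\lesssim\Lambda\tau^{1/2+\vartheta}$.

$(2)$ Let $|m|\le m_0$ and $r\ge3/2$. If $|\{m\ne0,|\Phi|\le\lambda\}|\le\ell\lambda^{1/r}$ for all $\lambda$, then $[G]_{p,J}\lesssim m_0\ell^{r/(r+1)}$. If also $|\Phi|\ge\Xi\,\ell^{-r/(r+1)}$ where $m\ne0$, with $\Xi\ge1$, this bound gains a factor $\Xi^{-1/7}$.

$(3)$ If $|m|\le m_0$ and $|\{m\ne0,|\Phi|\le\lambda\}|\le\ell\lambda$ for all $\lambda$, then $[G]_{p,J}\lesssim m_0\min\{(\tau\ell)^{1/3},\tau^{1/2}\ell^{1/4}\}$.

$(4)$ If $m,\Phi$ are constant and $\tau\le\nu^{-1}$, then $[G]_{p,J}\lesssim\nu^{-\vartheta}\tau^{1/2}|m|(\nu+|\Phi|)^{-1/2}$.
\end{lem}

\begin{proof}
Consider an interval of length $\tau'$ on which $|\Phi|\sim\lambda$ and $|m|\le m_0$. The total variation of $G$ is at most $m_0\tau'$. Its oscillation is $O(m_0/\lambda)$ by integration by parts. Interpolation gives
\[
[G]_p\lesssim m_0\tau'\la\lambda\tau'\ra^{-1/2+\vartheta}.
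\]
This proves (4). Summing over dyadic $\lambda\lesssim1$ proves (1). For (2), insert $\tau'\le\ell\lambda^{1/r}$. The terms decay geometrically on both sides of $\lambda=\ell^{-r/(r+1)}$, and at least like $\lambda^{-1/7}$ above it. For (3), use $\min(\tau,\ell\lambda)\le\tau^{1-1/r}(\ell\lambda)^{1/r}$ and apply (2) with $r=2,3$.
\end{proof}

We use a weight of the type introduced by Foias and Temam \cite{FT}:
\[
[\xi]_t=2+|\xi|+\sqrt D,\qquad\mathcal W=[\xi]_t^{\,n}e^{\sqrt D}.
\]
A \emph{$\xi$-block} is a time interval on which $D(\cdot,\xi)$ increases by at most one. On such an interval $\mathcal W$ is comparable to a constant. Taking the supremum over the $\xi$-blocks $I$ in the time interval considered, set
\[
\|a\|_\xi=\sup_I\Big(\sup_I\mathcal W\Big)\|a(\cdot,\xi)\|_{V^p(I)},\qquad\|a\|_Y=\big\|\|a\|_\xi\big\|_{L^2_\xi}.
\]

\section{The linear stability}\label{s3}

\subsection{Dynamics of waves and potential vorticity}

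Let $\mathsf LZ=((\beta-1)U^2,-\beta U^1,-\alpha\Theta,\alpha U^3)$, and let $\PP$ be the orthogonal projection onto $(\zeta,0)^\perp\subset\mathbb C^4$. Then $\hat Z=\PP\hat Z$ and
\begin{equation}\label{fourier}
(\p_t+\nu|\zeta|^2)\hat Z=\PP\big(\mathsf L\hat Z-\widehat{U\cdot\na_LZ}\big)+k|\zeta|^{-2}\hat U^2(\zeta,0).
\end{equation}
Define the linear and nonlinear potential vorticities by
\[
q=\p_xU^2-(\p_y-t\p_x)U^1-\tfrac{\beta-1}\alpha\p_z\Theta,\qquad Q=q-\alpha^{-1}(\na_L\times U)\cdot\na_L\Theta .
\]
We have $(\na\times V+\beta\mathrm e_3)\cdot\na\mathcal T=\alpha^2(\beta-1+Q)$. The equations for $\na\times V$ and $\na\mathcal T$ therefore give Ertel's identity
\begin{equation}\label{ertel}
(\p_t-\nu\Delta_L)Q=-U\cdot\na_LQ+\frac{2\nu}\alpha\sum_j(\na_L\times\p^L_jU)\cdot\na_L\p^L_j\Theta .
\end{equation}

Put
\[
g=\big(kt-\eta,\,k,\,0,\,-\tfrac\beta\alpha l\big),\qquad g^*=\big(kt-\eta,\,k,\,0,\,-\tfrac{\beta-1}\alpha l\big).
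\]
Then $\hat q=ig^*\cdot\hat Z$ and $g^*\cdot g=k^2+(\eta-kt)^2+\mu l^2\sim|\zeta|^2$. Define
\[
\omega=\alpha\Big(1+(\mu-1)\frac{l^2}{|\zeta|^2}\Big)^{1/2},\qquad
\Pi_0=\frac{g\otimes g^*}{g^*\cdot g},\qquad
\Pi_\pm=\frac12(\PP-\Pi_0)\Big(1\pm\frac{\mathsf L}{i\omega}\Big)(\PP-\Pi_0).
\]
These are smooth functions of $\zeta\neq0$, homogeneous of degree zero. Also $\omega\sim1$ and $\Pi_0+\Pi_++\Pi_-=\PP$.

When $k=0$, let $(n_1,n_2)=(l,-\eta)/|\xi|$ and
\begin{equation}\label{eig}
e_\pm=\frac1{\sqrt2}\Big(\frac{(\beta-1)n_1}{\pm i\omega},\,n_1,\,n_2,\,\frac{\alpha n_2}{\pm i\omega}\Big).
\end{equation}
Then $\PP\mathsf Le_\pm=\pm i\omega e_\pm$, $g^*\cdot e_\pm=0$ and $\PP\mathsf Lg=0$. From now on $\la\cdot,\cdot\ra$ is the inner product on $\mathbb C^4$ with weight $\beta/(\beta-1)>0$ on the first coordinate. The vectors $e_\pm$ and the normalization $e_0$ of $g$ are orthonormal for it. So for $k=0$, $\Pi_\sigma$ is the orthogonal projection onto $e_\sigma$.

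\begin{lem}\label{proj}
For distinct $\sigma,\sigma'\in\{0,\pm1\}$,
\[
|\p_t\Pi_\sigma|+|\Pi_\pm\mathsf L\PP\mp i\omega\Pi_\pm|+|\Pi_\sigma\Pi_{\sigma'}|\lesssim\chi .
\]
\end{lem}

\begin{proof}
The unit vector $\zeta/|\zeta|$ moves with speed $\chi$, which bounds the first term. The other two matrices vanish for $k=0$ by the preceding computation. They also vanish for $l=0$. Indeed, $\PP-\Pi_0$ is then the projection onto the last two coordinates, it commutes with $\mathsf L$, and $\mathsf L^2=-\alpha^2$ on its range. By smoothness and homogeneity both matrices are $O(|kl|/|\zeta|^2)$.
\end{proof}

The amplitudes $a_\sigma=e^{-i\sigma\int_0^t\omega}\Pi_\sigma\hat Z$ thus satisfy
\begin{equation}\label{wave}
(\p_t+\nu|\zeta|^2)a_\pm=O(\chi)\hat Z-e^{\mp i\int_0^t\omega}\Pi_\pm\widehat{U\cdot\na_LZ}.
\end{equation}

\begin{lem}\label{lin}
Suppose $(\p_t+\nu|\zeta|^2)a=E_1a+E_2a'+\p_tG$ with $|E_1|+|E_2|\lesssim\chi$. Then
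\[
\|a\|_\xi\lesssim\la\xi\ra^n|a(0)|+\|a'\|_\xi+\sup_I\Big(\sup_I\mathcal W\Big)[G]_{p,I},
\]
where $I$ runs over the $\xi$-blocks. The constant is independent of the time interval.
\end{lem}

\begin{proof}
For $t'\le t$ we have $\mathcal W(t)e^{-D(t)/2}\lesssim\mathcal W(t')e^{-D(t')/2}$. If $E_1=E_2=0$, split Duhamel's integral at the integer values of $D$, apply \eqref{young} on each piece and sum a geometric series. In general, subtract this solution. Gronwall's inequality and \eqref{elem} bound the weighted supremum of the difference. Its equation then bounds its total variation on each block.
\end{proof}

\subsection{Resonances of the nonzero modes}

For $k=0$ we have $\omega=\alpha f(\eta/l)$, where
\[
f(s)=\Big(\frac{s^2+\mu}{s^2+1}\Big)^{1/2},\qquad f(\infty)=1 .
\]
The only zero of $f'$ is $0$, and $f''(0)\ne0$. One computes $f'^2=(f^2-\mu)(1-f^2)^3/((1-\mu)f)^2$. Hence $\phi(\eta)=\pm f(\eta/l)$ satisfies, for $\eta l\ne0$,
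\begin{equation}\label{ode}
\eta\phi'=\frac{(\phi^2-\mu)(1-\phi^2)}{(1-\mu)\phi},\qquad
\phi''=-\psi(\phi)\phi'^2,\qquad
\psi(x):=\frac1x-\frac x{x^2-\mu}+\frac{3x}{1-x^2}.
\end{equation}

\begin{lem}\label{psi}
Let $|\Sigma|$ lie in the closed interval with endpoints $\rho$ and $1$. Consider $\Psi(x)=\psi(x)+\psi(\Sigma-x)$ for $|x|$ and $|\Sigma-x|$ in the open interval. Then $\Psi$ can vanish only if $\mu<1$ and $P:=x(\Sigma-x)>0$, and for at most one value of $P$. A zero is simple if $x\ne\Sigma/2$, and double if $x=\Sigma/2$.
\end{lem}

\begin{proof}
The function $\psi$ is odd, and
\[
\psi'=-\frac1{x^2}+\frac{x^2+\mu}{(x^2-\mu)^2}+\frac{3(1+x^2)}{(1-x^2)^2}>0
\]
on the range considered. Since $\Sigma\ne0$, there is no zero with $P<0$. For $P>0$ write $\Psi=\frac\Sigma P(\Psi_1-\Psi_2)$, where
\[
\Psi_1=\frac{3P(1-P)}{(1+P)^2-\Sigma^2},\qquad
\Psi_2=\frac{\mu(\Sigma^2-3P-\mu)}{(P+\mu)^2-\mu\Sigma^2}.
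\]
Both denominators are positive. If $\mu>1$, then $4<4P\le\Sigma^2\le\mu$, so $\Psi_1<-3$ and $\Psi_2\ge-3/2$. If $\mu<1$, then $4\mu<4P\le\Sigma^2\le1$. In this case $\Psi_1,\Psi_2>0$ and
\[
\p_P\log\frac{\Psi_1}{\Psi_2}\ge\frac1P-\frac1{1-P}-\frac{2(1+P)}{P(2+P)}+3\ge3-\frac43-\frac12>0 .
\]
So there is at most one zero in $P$, and it is simple. Finally $dP/dx=\Sigma-2x$.
\end{proof}

\begin{lem}\label{curve}
$(1)$ If $\mu>4$, the curve $f(s')-f(s'')=1$ is regular and has nonzero curvature.

$(2)$ If $\mu<1/4$, the curve $\mathcal C=\{f(s')+f(s'')=1\}$ is compact and regular. Its curvature has no zero if $\mu>1/8$. If $\mu=1/8$, it vanishes only where $s'=\pm s''$, to second order. If $\mu<1/8$, it has exactly one zero up to sign changes and exchange of $s',s''$. This zero is simple, and $|f'(s')/f'(s'')|=\varsigma(\mu)^{\pm1}$ there. Moreover $\varsigma>1$, $\varsigma$ is analytic, and $\varsigma'<0$.
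\end{lem}

\begin{proof}
Neither curve contains the origin, so both are regular. On the axes the curvature is nonzero because $f''(0)\ne0$. Elsewhere, by \eqref{ode}, it is a nonvanishing multiple of $\Psi(x)$, with $\Sigma=1$ and the regular parameter $x=f(s')$. For $\mu<1/4$ we have $\Psi\to-\infty$ as $x\downarrow\rho$, and $\Psi(1/2)=4(1-8\mu)/(1-4\mu)$. The statements on curvature now follow from Lemma \ref{psi}.

On $\mathcal C$, $|f'(s')/f'(s'')|=\mathsf v(x)/\mathsf v(1-x)$. This quotient equals $1$ at $x=1/2$, and its logarithmic derivative is $-\Psi$. For $\mu<1/8$, the zero of $\Psi$ in $(\rho,1/2)$ is thus its unique and nondegenerate maximum. Hence $\varsigma>1$ is analytic, and at that point
\[
2(\log\varsigma)'=((1-x)^2-\mu)^{-1}-(x^2-\mu)^{-1}<0.\qedhere
\]
\end{proof}

\subsection{Resonances of the zero modes}

An interaction consists of inputs $(\xi_1,\sigma_1)$, $(\xi_2,\sigma_2)$ and an output $(\xi_3,\sigma_3)$, with $\xi_3=\xi_1+\xi_2$. Its resonance function is
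\[
\Phi=\sigma_1\omega_1+\sigma_2\omega_2-\sigma_3\omega_3,\qquad\omega_j=\omega(\zeta_j).
\]
In this subsection all $k_j=0$, $\sigma_1\sigma_3\ne0$, and the $l_j$ are not all zero. We regard $\Phi$ as a function of $(\eta_1,\eta_3)$ and write $\p=\p_{\eta_1}$. The size of $\na\Phi$ is comparable to the largest difference between the velocities
\begin{equation}\label{vel}
v_j=\sigma_j\p_\eta\omega(\xi_j),\qquad|v_j|\sim|\sigma_j|\,|\eta_j|\,l_j^2|\xi_j|^{-4}.
\end{equation}
Call a factor \emph{dispersive} if $\sigma_jl_j\ne0$. Let $r_0=4$ if $\mu=1/8$, and $r_0=3$ otherwise.

\begin{lem}\label{crit}
Let the $l_j$ be real. At every zero of $\Phi$ the following hold.

$(1)$ If $\na\Phi=0$, then $\det\na^2\Phi\ne0$ and $\p^2\Phi\ne0$.

$(2)$ $\p^j\Phi\ne0$ for some $1\le j\le r_0$.
\end{lem}

\begin{proof}
Since $\omega=\alpha$ only for $l=0$, at most one factor is nondispersive at a zero of $\Phi$.

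(1) Suppose one factor is nondispersive. Then the other two have $\eta=0$, and in their variables the Hessian is diagonal and invertible. If the nondispersive factor is an input, this gives $\p^2\Phi\ne0$. If it is the output, then $(\sigma_1+\sigma_2)\rho=\pm1$. So $\sigma_1=\sigma_2$ and the Hessian is definite.

Suppose all factors are dispersive. Their common velocity is nonzero, since otherwise all $\omega_j$ would be equal. Put $(x_1,x_2,x_3)=\alpha^{-1}(\sigma_1\omega_1,\sigma_2\omega_2,-\sigma_3\omega_3)$. These numbers sum to zero, so they are the roots of an equation $x^3=ax+e$. The first identity in \eqref{ode} and $\eta_1+\eta_2=\eta_3$ give $\mu a=3e^2$. By the second, the Hessian determinant is a positive multiple of $\sum_{i<j}\psi(x_i)\psi(x_j)$. It suffices to prove that this sum is positive.

Write $\psi=P_1/P_2$ with $P_1=3x^4-2\mu x^2-\mu$ and $P_2=x(x^2-\mu)(1-x^2)$. With $b=2\mu-3a$, the cubic equation and Newton's identities give
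\begin{gather*}
P_1(x_1)P_1(x_2)=(3\mu a-\mu b-ab^2)x_3^2+e(b^2+3\mu)x_3+a^2b^2+3\mu ab-3\mu a^2+\mu^2,\\
\textstyle\sum P_2(x_j)=e(3+3\mu-5a),\qquad\sum x_jP_2(x_j)=a\big(2(1+\mu)a-2a^2-3\mu\big),\\
\textstyle\sum x_j^2P_2(x_j)=e\big(5(1+\mu)a-7a^2-3\mu\big).
\end{gather*}
Consequently
\[
\sum_{i<j}\psi(x_i)\psi(x_j)=\frac{\mu\,\mathcal R}{\prod_j(x_j^2-\mu)(1-x_j^2)},\qquad
\mathcal R=12a^3-16\mu a^2+(8\mu^2-24\mu)a+9\mu^2+3\mu .
\]
The denominator is positive. If $\mu<1$, resonance forces $\rho<1/2$, and $4a^3\ge27e^2$ gives $a\ge\frac32\rho>3\mu$. On this range $\p_a\mathcal R\ge(36-\frac{64}3)a^2>0$, and
\[
\mathcal R|_{a=3\rho/2}=\tfrac32\rho^2(1-2\rho)(2-\rho)(1+4\rho)>0 .
\]
If $\mu>1$, label the roots so that $x_1x_2>0$. Then $a>3$ and $\mu>x_3^2=a+x_1x_2>a+1$. For $\mu\ge a+1$ we have $\p_\mu\mathcal R\ge10a+21$, and $\mathcal R|_{\mu=a+1}=(a-3)(4a^2-3a-4)>0$.

(2) If an input is nondispersive, use that $f'$ and $f''$ have no common zero. Otherwise we may assume $v_1=v_2=\alpha c$. If $c=0$, all $\eta_j$ vanish and (1) applies. Let $c\ne0$, and let $\Sigma=x_1+x_2$ with $x_j=\sigma_j\omega_j/\alpha$. By \eqref{ode}, $\p^2\Phi=-\alpha c^2\Psi(x_1)$. If this vanishes, then $\p^3\Phi=-\alpha c^3\Psi'(x_1)$. If that vanishes too, Lemma \ref{psi} gives $x_1=x_2$ and $\p^4\Phi=-\alpha c^4\Psi''(x_1)\ne0$. In this last case $\eta_1=\eta_2$ and $|l_1|=|l_2|$. Resonance then forces $l_3=0$ and $|x_1|=1/2$. Thus $\psi(1/2)=0$, that is, $\mu=1/8$.
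\end{proof}

Apply (S2) on the closed sets where each $l_j$ is either zero or at least one in modulus. For integer $l_j$ and $|\xi_j|\le R$, $R\ge2$, we get
\begin{equation}\label{quant}
|\Phi|+|\na\Phi|\sum_{j=1}^{r_0}|\p^j\Phi|+|\p^2\Phi|\,|\det\na^2\Phi|\gtrsim R^{-C}.
\end{equation}
We call $\mu$ \emph{transversal} if, for all such interactions and all $R\geq2$,
\begin{equation}\label{trans}
\max_j|\eta_j|\lesssim R^C(|\Phi|+|\na\Phi|).
\end{equation}

\begin{lem}\label{ae}
Every $\mu\in[1/4,4]\setminus\{1\}$, and almost every other $\mu$, is transversal.
\end{lem}

\begin{proof}
If exactly one factor is nondispersive, \eqref{trans} follows from \eqref{vel}. If two are, then $|\Phi|\gtrsim R^{-2}$. This last bound also holds if all three are dispersive and $1/4\le\mu\le4$.

In the remaining case consider the map $(\eta_1,\eta_3,\mu)\mapsto(\Phi,\na\Phi)$. With $x_j$ as in the proof of Lemma \ref{crit}(1),
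\[
\p_\mu\Phi=\frac{\alpha}{2(1-\mu)}\sum_j(x_j^{-1}-x_j),
\]
which is bounded away from zero when $\Phi$ is small. The zeros of the map are therefore nondegenerate, by Lemma \ref{crit}. By (S1), for each $(l_1,l_2)$ they occur at only $O(1)$ values of the parameter. By Borel--Cantelli, almost every $\mu$ stays at distance at least $c(\mu)|l_1,l_2|^{-3}$ from these values, for all $(l_1,l_2)$. Suppose $|\Phi|+|\na\Phi|\le R^{-C'}$ with $C'$ large. Then \eqref{quant} and the inverse function theorem produce a zero within distance $R^{C-C'}$, a contradiction.
\end{proof}

\section{The nonlinear stability}\label{s4}

\subsection{The bootstrap argument}

By approximation we may take $H^\infty$ data. For fixed $\nu$, the usual Duhamel iteration applies in the norms $\|\sup_t\mathcal W|\hat Z|\|_{L^2}$, because $\sqrt D$ is subadditive and the heat kernel gains a derivative. The solution continues while these norms are bounded, and all quantities below are finite and continuous in the final time. So it is enough to prove a priori estimates.

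Let $\mathbf a=(a_+,a_-,a_0,b,\tilde b)$, where
\[
b=\la k,l\ra^{-1}\hat Q,\qquad\tilde b=\la k,l\ra^{-1}\la\nu^{1/2}\zeta\ra^{-1}\hat q .
\]

\begin{pro}\label{A}
For every large $n$ there is $C_n$ with the following property. For each $L\ge1$ there is $\delta_0>0$ such that, if $\|Z_\ini\|_{H^{n+1}}\le\delta_0\nu^\gamma$, the solution exists on $[0,2L\nu^{-1/2}]$ and
\[
\|\mathbf a\|_Y\le C_n\|Z_\ini\|_{H^{n+1}},\qquad\|\mathbf a_{\ne}\|_Y\le C_n\|(Z_\ini)_{\ne}\|_{H^{n+1}}.
\]
\end{pro}

The zero mode solves the $x$-independent system with the force $\mathcal F=-\PP\na\cdot(U_{\ne}\otimes Z_{\ne})_0$. Let $P_\Lambda$, $\Lambda=1,2,4,\dots$, be a smooth dyadic partition of unity in frequency. Its symbols $p_\Lambda$ are supported in $\Lambda/2\le|\xi|\le2\Lambda$ for $\Lambda\ge2$.

\begin{pro}\label{B}
Let $N$ be large and assume \eqref{small}, without the $L^1$ norm if $\mu$ is transversal. Suppose $\|\mathcal F(t)\|_{H^{N-2}}\le C_1\epsilon^2e^{-\nu^{1/3}t}$ on $[0,t^*]$. If $\delta$ is small depending on $C_1$, then on this interval, uniformly in $t^*$,
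\[
\|P_1Z_0\|_{L^2}\lesssim\epsilon,\qquad\|P_\Lambda Z_0\|_{L^2}\lesssim\epsilon\Lambda^{2-N}e^{-\nu t/4}\quad(\Lambda\ge2).
\]
\end{pro}

\begin{proof}[Proof of Theorem \ref{stab}]
Put $t_j=jL\nu^{-1/2}$. For $k\ne0$ and $t\in[t_1,t_2]$, \eqref{elem} gives $\sqrt D\gtrsim L^{1/2}\nu^{1/4}(|\zeta|+t_1)$. We can therefore fix $L$ so that Proposition \ref{A}, with $n=N-1$ or $n=N-4$, implies
\begin{equation}\label{contr}
\|(u,\theta)_{\ne}(t)\|_{H^N}\le e^{-4\nu^{1/4}t_1}\|(u,\theta)_{\ne}(0)\|_{H^{n+1}},\qquad t_1\le t\le t_2,
\end{equation}
in the original coordinates. With $n=N-1$ it also gives \eqref{c2} on $[0,t_2]$. For the damping estimate we use
\[
|\zeta|\,|(\hat U^1,\hat U^2)|\lesssim|\hat q|+|k,l||\hat Z|\lesssim\la\xi\ra^2|\mathbf a|,\qquad\la t\ra\lesssim\la\xi\ra|\zeta|\quad(k\ne0).
\]

We claim that for each $j\ge1$ the solution exists up to $t_{j+1}$ and
\begin{equation}\label{late}
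\|(u,\theta)_{\ne}(t)\|_{H^N}\le\epsilon e^{-2\nu^{1/4}t},\qquad t_1\le t\le t_{j+1}.
\end{equation}
For $j=1$ this follows from \eqref{contr}. Assume it for $j$. The force $\mathcal F$ can be computed in either frame, so Proposition \ref{B} applies up to $t_{j+1}$, with $C_1$ independent of $j$. Hence $\|(u,\theta)(t_j)\|_{H^{N-3}}\lesssim\epsilon$. The system \eqref{pert} is autonomous. Applying Proposition \ref{A} and \eqref{contr} from time $t_j$, with $n=N-4$, proves the claim for $j+1$.

For $t\ge t_1$ we have $\nu^{1/4}t\ge t^{1/2}$. Thus \eqref{late} absorbs the powers of $t$ lost in changing frames, and \eqref{c2} holds for all times. It implies the nonzero mode part of \eqref{c1}. Proposition \ref{B} gives the rest of \eqref{c1}, except for the dissipation of $P_1Z_0$. That follows from the identity $\frac12\frac d{dt}\|Z_0\|^2+\nu\|\na Z_0\|^2=\int\la\mathcal F,Z_0\ra$. The last assertion of the theorem follows from Lemma \ref{ae}.
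\end{proof}

\subsection{Estimates up to time $\nu^{-1/2}$}

We prove Proposition \ref{A}. Constants in the nonlinear estimates may depend on $L$. We show that every quadratic term contributes at most $C\nu^{-\gamma}\|\mathbf a\|_Y^2$, and at most $C\nu^{-\gamma}\|\mathbf a\|_Y\|\mathbf a_{\ne}\|_Y$ on $k\ne0$. The linear structure is triangular: Lemma \ref{lin} controls $b$, then $a_0$ and $\tilde b$ are recovered from $b$, and then Lemma \ref{lin} controls $a_\pm$. So these bounds and continuity imply the proposition.

\paragraph{Step 1: reduction to one triad.}
Each quadratic term is a finite sum of convolutions with integrand
\[
m(t,\xi_1,\xi_2)\,e^{i\int_0^t\Phi}\,\mathbf a_i(\xi_1)\mathbf a_j(\xi_2),
\]
where the components $b,\tilde b$ carry the sign $\sigma=0$. Index $1$ refers to the transporting velocity.

Fix $\xi_1,\xi_2$ and a $\xi_3$-block. Cut it into $O(1)$ pieces on each of which the same input $\xi_*$ has the smaller value of $[\,\cdot\,]_t$. Cut again at the integer values of $D(\cdot,\xi_*)$. On a resulting interval $J$, each $D(\cdot,\xi_j)$ increases by at most $4$. Put
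\[
\tau=|J|,\qquad H=\sup_J[\xi_*]_t,\qquad\Lambda=\max_j\sup_J|\zeta_j| .
\]
Since $|\zeta_j|^2$ is quadratic in $t$, Cauchy--Schwarz and \eqref{elem} give
\begin{equation}\label{block}
\nu\Lambda^2\tau\lesssim1,\qquad\tau\lesssim\nu^{-1/2},\qquad|\zeta_*|\lesssim H\nu^{-1/2},\qquad\Lambda\int_J\frac{|k_j|}{|\zeta_j|}dt\lesssim\nu^{-1/2}.
\end{equation}
If $k_*\ne0$, then also $t\lesssim HT$ on $J$, and so $|\zeta_*|\lesssim H^2T$.

Call $m$ \emph{admissible} if
\begin{equation}\label{adm}
\Big[\int^tm\,e^{i\int\Phi}\Big]_{p,J}\lesssim H^C\nu^{-\gamma}.
\end{equation}
This property suffices. Indeed, $\mathcal W(\xi_3)\lesssim H^{-n}\mathcal W(\xi_1)\mathcal W(\xi_2)$ on $J$, and $H^2\gtrsim\la\xi_*\ra^2+j$ if $D(\cdot,\xi_*)\in[j,j+1]$. For $n\ge C+4$, \eqref{young} and summation in $j$ bound the contribution of the triad by
\[
\nu^{-\gamma}\big(\la\xi_1\ra^{-2}+\la\xi_2\ra^{-2}\big)\|\mathbf a\|_{\xi_1}\|\mathbf a\|_{\xi_2}.
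\]
Since $\la\xi\ra^{-2}\in L^2$, the convolution inequality $L^1*L^2\subset L^2$ gives the required bounds.

By \eqref{block} and Lemma \ref{osc}(1), $m$ is admissible on any semialgebraic part of $J$ where
\begin{equation}\label{easy}
|m|\lesssim H^C\Big(1+\Lambda\sum_j\frac{|k_j|}{|\zeta_j|}+\Lambda|\Phi|^{1/2}\Big).
\end{equation}
To see this, split according to the largest term on the right. In particular, all transport terms with $\sigma_1=0$ are admissible. Their velocity is parallel to that of $g(\zeta_1)$, whose product with $\zeta_2$ is at most $|k_1||\zeta_2|+|k_2||\zeta_1|$ in modulus.

\paragraph{Step 2: potential vorticity.}
The transport term in the equation for $b$ has symbol $O(H\Lambda)$, because $\la k_2,l_2\ra\lesssim H\la k_3,l_3\ra$. If $\sigma_1\ne0$, then $|\Phi|=\omega_1\gtrsim1$ and \eqref{easy} holds. Next,
\begin{equation}\label{cross}
|\zeta_1\times\zeta_2|=|\zeta_*\times\zeta_3|\le|\zeta_*||k_3,l_3|+H|\zeta_3| .
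\end{equation}
So the last term of \eqref{ertel}, divided by $\la k_3,l_3\ra$, has symbol $O(\nu\Lambda^2H|\zeta_*|)$. Its integral over $J$ is $O(H^2\nu^{-1/2})$.

We recover $\tilde b$ and $a_0=-i\hat q\,g/(g^*\cdot g)$ from $q=Q+\alpha^{-1}(\na_L\times U)\cdot\na_L\Theta$. For $a_0$ we first exclude $k=l=0$, $|\eta|\le1$. The coefficients of $b$ are then bounded, with bounded variation. By \eqref{cross}, the quadratic symbols are $O(H\min(\Lambda,\nu^{-1/2}))$. Therefore
\[
\|me^{i\int\Phi}\|_{V^p(J)}\lesssim H\min(\Lambda,\nu^{-1/2})\la\tau\ra^{1/2+\vartheta}\lesssim H\nu^{-1/2-\vartheta},
\]
and the summation of Step 1 applies. On the excluded frequencies, $a_0=\hat U^1\mathrm e_1$ solves a heat equation. Its nonlinearity is in divergence form and has a bounded symbol, so \eqref{easy} holds.

\paragraph{Step 3: reductions for the waves.}
It remains to treat \eqref{wave} with $\sigma_1\sigma_3\ne0$. Incompressibility gives $|m|\lesssim\min(|\zeta_2|,|\zeta_3|)$. If $\tau\le1$, then $\int_J|m|\lesssim\nu^{-1/2}$. So assume $\tau\ge1$, which implies $\Lambda\lesssim\nu^{-1/2}$.

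We may also assume
\begin{equation}\label{null}
|m|\lesssim\min_j|\zeta_j| .
\end{equation}
If $\sigma_2=\sigma_3$, the region $|\zeta_1|\ll|\zeta_2|$ has $|\Phi|\gtrsim1$ and is covered by \eqref{easy}. On its complement \eqref{null} holds. If $\sigma_2\ne\sigma_3$, Lemma \ref{proj} lets us replace $\Pi_{\sigma_3}(\zeta_3)$ by $\Pi_{\sigma_3}(\zeta_3)-\Pi_{\sigma_3}(\zeta_2)$. The error, written in terms of $\hat Z(\xi_2)$, satisfies \eqref{easy}. The difference of projections is $O(\min(1,|\zeta_1|/|\zeta_2|))$, which gives \eqref{null}.

If $k_*=0$, then $|m|\lesssim H$ and we are done. Let $k_*\ne0$. By \eqref{young}, we may change $\Phi$ by any function of $L^1_t$ norm $O(H^C)$. Since $\int|\omega_*-\alpha|dt\lesssim H$, we replace $\omega_*$ by $\alpha$.

If $\sigma_2=0$, express $a_0(\xi_2)$ through $\tilde b(\xi_2)$. The symbol becomes $O(\la k_2,l_2\ra)$. This is $O(H)$ if $\xi_*=\xi_2$. If $\xi_*=\xi_1$, it is $O(H+|k_3|+|l_3|)$, while $|\Phi|\ge|\omega_3-\alpha|\gtrsim l_3^2/\Lambda^2$. In both cases \eqref{easy} holds.

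\paragraph{Step 4: three waves.}
Let $\xi',\xi''$ be the two frequencies other than $\xi_*$. Then $\xi'-\xi''=\pm\xi_*$, so $1\le|k'-k''|\le H$. Label them so that $k''\ne0$, and put $l=l'$. We may replace $l''$ by $l$ in the phase, because $\int|\p_l\omega|dt\lesssim1$ for $k\ne0$. We may also replace $\omega$ by $\alpha f((\eta-kt)/l)$, since the error is $O(k^2/|\zeta|^2)$. If $l=0$ the resulting phase satisfies $|\Phi|\ge\alpha$. Otherwise
\[
\Phi=\alpha\big(\pm1\pm f(s')\pm f(s'')\big),\qquad s'=\frac{\eta'-k't}l,\qquad s''=\frac{\eta''-k''t}l,
\]
and from now on the two labels may be exchanged. By \eqref{easy} and \eqref{null}, we may restrict to $|\Phi|\le H^{-C'}$, with $C'$ as large as needed, and assume
\begin{equation}\label{m3}
|m|\lesssim|l|\min\big(\la s'\ra,\la s''\ra,|s'-s''|\big).
\end{equation}
We also have
\begin{equation}\label{l3}
|l||s'-s''|\lesssim H^2T,\qquad|l|\big(\la s'\ra+\la s''\ra\big)\lesssim\Lambda .
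\end{equation}
Note that $\nu^{-5/9}=T^{5/3}$ and $\nu^{-7/12}=T^{7/4}$.

\emph{Case 1: $1/4\le\mu\le4$.} In the open interval $|\Phi|\gtrsim1$. For $\mu=1/4$, a small phase satisfies $|\Phi|\gtrsim s'^2+s''^2$. For $\mu=4$, after relabelling, $s'$ is bounded and $|\Phi|\gtrsim\la s''\ra^{-2}$. In each case \eqref{easy} holds.

\emph{Case 2: $\mu>4$.} After relabelling, $\Phi=\pm\alpha F$ with $F=f(s')-f(s'')-1$. Here $s'$ is bounded and $|s'-s''|\gtrsim\la s''\ra$. Thus $|m|\lesssim|l|$ and $|l|\la s''\ra\lesssim H^2T$.

By Lemma \ref{curve} and (S2), $|F|+|\p_eF|+|\p_e^2F|\gtrsim\la s''\ra^{-C}$ for all unit vectors $e$. Fix a large $C_0$. On $|s''|\le C_0H$, the set $\{|\Phi|\le\lambda\}$ has measure $O(H^C|l|\lambda^{1/2})$. Lemma \ref{osc}(2) gives the bound $H^CT^{5/3}$.

On $|s''|\ge C_0H$ we have $|f'(s')|\sim1$ and $|f'(s'')|\sim|s''|^{-3}$. If $k'\ne0$, then $|k''|\le2H|k'|$. Hence $|\dot\Phi|\gtrsim1/|l|$, and the same bound follows. If $k'=0$, then $|\dot\Phi|\gtrsim1/(|l|S^3)$ where $|s''|\sim S$. Lemma \ref{osc}(3), \eqref{block} and \eqref{l3} give
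\[
|l|(\tau|l|S^3)^{1/3}=(\tau l^2S^2)^{1/3}(l^2S)^{1/3}\lesssim H^2T^{5/3}S^{-1/3},
\]
which is summable over dyadic $S$.

\emph{Case 3: $\mu<1/4$.} Now $\Phi=\pm\alpha F$ with $F=f(s')+f(s'')-1$. The point $(s',s'')$ is near $\mathcal C$, and moves on a line with direction $(k',k'')$ and speed $|k',k''|/|l|$. Cover $\mathcal C$ by finitely many small neighbourhoods. In each, choose orthonormal coordinates $(X,Y)$ in which $\mathcal C$ is a graph
\[
Y=h(X)=c_0X^j+O(X^{j+1}),\qquad c_0\ne0,\quad j\in\{2,3,4\}.
\]
This is possible by Lemma \ref{curve}, and $|F|\sim|Y-h(X)|$. We include charts centred at the two points with $s'=s''$.

First consider $|s'-s''|\sim d\le c/H$. If $k'+k''\ne0$, then $|k'|\le H|k'+k''|$, and
\[
|l\dot F|=\big|(k'+k'')f'(s'')+k'(f'(s')-f'(s''))\big|\gtrsim1 .
\]
If $k'+k''=0$, the line is parallel to the $X$ axis and $|X|\sim d$. In both cases $\{|\Phi|\le\lambda\}$ has measure $O(|l|d^{1-j}\lambda)$. Here $j=2$ unless $\mu=1/8$, when $j=4$. With $m_0=|l|d\lesssim H^2T$, Lemma \ref{osc}(3) gives, respectively,
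\[
m_0^{2/3}(\tau l^2)^{1/3}\lesssim m_0^{2/3}T,\qquad m_0^{1/4}(\tau l^2)^{1/2}\lesssim m_0^{1/4}T^{3/2}.
\]
Summation over dyadic $d$ gives \eqref{adm}.

Finally let $|s'-s''|\ge c/H$, so that $|m|\lesssim|l|\lesssim H^3T$. By Lemma \ref{osc}(2), it suffices to prove
\begin{equation}\label{sub}
|\{t:|\Phi|\le\lambda\}|\lesssim H^C|l|\lambda^{1/r},\qquad r=2\ \text{ if }\mu\notin\mathcal E,\quad r=3\ \text{ if }\mu\in\mathcal E .
\end{equation}
Lines making an angle of at least $\pi/4$ with the $X$ axis are transversal and satisfy \eqref{sub}. For a line $Y=\iota X+Y_0$ with $|\iota|\le1$,
\[
|\{X:|h(X)-\iota X-Y_0|\le\lambda\}|\lesssim\min\big(\lambda^{1/j},|\iota|^{-1}\lambda^{1/2}\big),
\]
because $|h'-\iota|\le|\iota|/2$ implies $|h''|\gtrsim|h'|\gtrsim|\iota|$. This settles $j\le r$. In the other cases it is enough that $|k',k''||\iota|\gtrsim H^{-C}$.

If $j=3$ and $\mu\notin\mathcal E$, the tangent has slope $\pm\varsigma^{\pm1}$. For $|k',k''|\gg H$, the slope $k''/k'$ is close to $1$ and $|\iota|\gtrsim1$. For $|k',k''|\lesssim H$ we have $|\iota|\gtrsim H^{-C}$, since $\varsigma$ is neither rational nor Liouville. If $j=4$, the tangent has slope $\pm1$. Since $k'\neq k''$, we have $|k',k''||\iota|\gtrsim1$ unless $k'=-k''$ and the chart is centred on $s'=s''$. In that case $\iota=0$ and $|h'|\gtrsim H^{-3}$. This proves \eqref{sub} and Proposition \ref{A}. \qed

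\subsection{Trilinear estimates for the zero modes}

Now all $k_j=0$. The equation for $a_{\sigma_3}$ has no linear coupling, and its quadratic symbols $m$ are independent of time. They vanish if $\sigma_1=0$ or if all $l_j=0$. We have $|m|\lesssim|\xi_1\times\xi_2|/|\xi_1|\le|\xi_3|$. Since the $\Pi_\sigma$ are exact projections, the argument for \eqref{null} gives
\begin{equation}\label{null0}
|m|\lesssim\frac{|\xi_1\times\xi_2|}{\max_j|\xi_j|}\lesssim\min\Big(\min_j|\xi_j|,\ \max_j|\eta_j|\Big)\qquad\text{if }\sigma_3\ne0,\ |\Phi|\le c .
\end{equation}
For $\sigma_3=0$ we symmetrize in the two inputs. Then
\begin{equation}\label{pv0}
|m|\lesssim|\Phi|\max_j|\xi_j| .
\end{equation}
This is clear if only one input is a wave. For two waves, compare the quadratic terms in the inviscid form of \eqref{ertel}. Both inputs have $q=0$, so the symbol of $\p_tq$ is $i\Phi/\alpha$ times that of $(\na\times U)\cdot\na\Theta$. Dividing by $|\xi_3|$ gives \eqref{pv0}.

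Let $R=2\nu^{-\kappa}$, with $\kappa>0$ to be fixed. We write $X\lessapprox X'$ for $X\lesssim R^CX'$, with $C$ independent of $\kappa$ and $N$. This absorbs powers of $|\log\nu|$. If $\mu$ is transversal, put $\mathsf A=1$ and $\mm(h)=1$. Otherwise put
\[
\mathsf A=\nu^{-(r_0-2)/(8r_0)},\qquad\mm(h)=h^{1/2}+\mathsf A^{-1}h^{1/r_0}.
\]
In this second case $\mm(h)h^{-1/2}$ is decreasing, and for $\nu^{1/2}\le h\lesssim1$,
\begin{equation}\label{mprop}
\mm(h)\lesssim\mathsf Ah^{1/2},\qquad\mm(h^{1/r_0})^2\lesssim\mathsf A\mm(h).
\end{equation}
Define
\[
\|w\|_{\mathcal M}=\sup_l\ \sup_{\nu^{1/2}\le|I|\le1}\frac{\|w(\cdot,l)\|_{L^2(I)}}{\mm(|I|)},\qquad
\mathcal I=\sum_{l_1,l_2}\iint\frac{|m|\,w_1(\xi_1)w_2(\xi_2)w_3(\xi_3)}{(\nu+|\Phi|)^{1/2}}\,d\eta_1d\eta_2,
\]
where $I$ is an interval and $w_j\ge0$. An interaction is called \emph{scattering} if $\sigma_2=0$, $\sigma_1=\sigma_3$ and $|\xi_2|\le R$.

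\begin{lem}\label{tri}
Fix a large constant $C_2$.

$(1)$ Suppose all frequencies are $O(R^{C_2})$. Then $\mathcal I\lessapprox\mathsf A\|w_1\|_{\mathcal M}\|w_2\|_2\|w_3\|_2$, and likewise with the indices $1,2$ exchanged. If $\eta_3$ is restricted to an interval of length $h\in[\nu^{1/2},1]$, then
\begin{equation}\label{M2}
\mathcal I\lessapprox\mathsf A\mm(h)\|w_1\|_{\mathcal M}\|w_2\|_{\mathcal M}\|w_3\|_2 .
\end{equation}

$(2)$ Suppose one input $\xi_*$ has $|\xi_*|\le R$, and $|\xi_3|\sim\Lambda\ge R^{C_2}$. Then $\mathcal I\lessapprox\Gamma\prod_j\|w_j\|_2$, where $\Gamma=\Lambda^{3/2}$ for scattering and $\Gamma=\Lambda$ otherwise.
\end{lem}

\begin{proof}
One of the $l_j$ takes $\lessapprox1$ values, so we may fix all of them. A \emph{slice} of a set $E$ is its intersection with a line on which one $\eta_j$ is constant. If for one $j$ all slices have measure at most $\ell$, Cauchy--Schwarz gives
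\begin{equation}\label{slice}
\iint_Ew_1w_2w_3\le\ell^{1/2}\prod_j\|w_j\|_2 .
\end{equation}
By (S1), $\{|\Phi|\le\lambda,\ |\na\Phi|\sim d\}$ is a union of two sets with slices $O(\lambda/d)$. Decompose dyadically in $\nu+|\Phi|$ and $\nu+|\na\Phi|$. It follows that
\begin{equation}\label{princ}
|m|^2\lessapprox\Gamma^2(|\Phi|+|\na\Phi|)\quad\Longrightarrow\quad\mathcal I\lessapprox\Gamma\prod_j\|w_j\|_2 .
\end{equation}

(1) For transversal $\mu$, use \eqref{trans}, \eqref{null0}, \eqref{pv0} and \eqref{princ}. Assume that $\mu$ is not transversal. Wherever the kernel of $\mathcal I$ is $\lessapprox1$, we have $\mathcal I\lessapprox\|w_1\|_2\|w_2\|_2\|w_3\|_1$, which suffices. This covers $\sigma_3=0$ and $|\Phi|\gtrapprox1$. By \eqref{quant}, the rest is covered by $\lessapprox1$ squares in $(\eta_1,\eta_3)$, each of one of two types:

(a) $|\na\Phi|\gtrapprox1$, and $|\p^j\Phi|\gtrapprox1$ for one $j\le r_0$;

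(b) $|\p^2\Phi|\gtrapprox1$, and $\na\Phi$ is bi-Lipschitz with constant $\lessapprox1$.

\noindent On each square it suffices to bound $\lambda^{-1/2}\iint_{|\Phi|\le\lambda}w_1w_2w_3$ for $\nu\le\lambda\le1$.

In type (a) the slices are $\lessapprox\lambda$, which gives the first estimate. For \eqref{M2} they can be taken $\lessapprox\min(\lambda,h)$. Also, $\eta_1$ and $\eta_2$ lie in $O(1)$ intervals of length $\lessapprox(h+\lambda)^{1/r_0}$. The resulting constant is
\[
\min(1,h/\lambda)^{1/2}\,\mm\big((h+\lambda)^{1/r_0}\big)^2\lesssim\mathsf A\min(1,h/\lambda)^{1/2}\mm(h+\lambda)\lesssim\mathsf A\mm(h).
\]

In type (b), decompose according to $|\na\Phi|+\lambda^{1/2}\sim d$. Each piece has diameter $\lessapprox d$ and splits into two sets with slices $\lessapprox\lambda/d$. The first estimate follows from $d^{-1/2}\mm(d)\lesssim\mathsf A$. If $d\le h$, \eqref{M2} follows from $d^{-1/2}\mm(d)^2\lesssim\mathsf A\mm(h)$. If $d>h$, moving $\eta_3$ within its interval changes $\Phi$ by $O(hd)$. So $\eta_1,\eta_2$ lie in $O(1)$ intervals of length $\lessapprox\ell:=(\lambda+hd)^{1/2}$, and $\ell\ge h$. The slices can be taken $\lessapprox\min(\lambda/d,h)\sim\lambda h/\ell^2$. The constant is then $h^{1/2}\mm(\ell)^2/\ell\lesssim\mathsf A\mm(h)$.

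(2) We verify the hypothesis of \eqref{princ}. We may assume $\sigma_3\ne0$ and $|\Phi|\le c$. By \eqref{null0}, $|m|^2\lessapprox d_0:=\min(1,\max_j|\eta_j|)$.

Consider scattering. If $l_1l_3=0$, then $|\Phi|\gtrsim\Lambda^{-2}$. Otherwise \eqref{vel} gives $|\na\Phi|\gtrsim|v_1|+|v_3|\gtrsim\Lambda^{-3}d_0$.

In the other cases the low input is a wave. The high input has a sign $\sigma'\ne\sigma_3$, and $\omega_*$ is close to $j\omega_3$ with $j=|\sigma'-\sigma_3|\in\{1,2\}$. Fix a small $c_1$. If $c_1\le|\eta_3/l_3|\le1/c_1$, the velocities of the two high factors differ by $\gtrsim\Lambda^{-1}$. If $l_*\ne0$ and $|\eta_*/l_*|\ge c_1$, then $|v_*|\gtrsim R^{-3}\gg|v_3|$. Otherwise each of $\omega_*/\alpha$ and $\omega_3/\alpha$ is close to $1$ or $\rho$, and two possibilities remain.

If $\omega_3$ is close to $\alpha$, then either $j=1$ and $l_*=0$, or $j=2$ and $\mu=4$. In both cases $|\Phi|\gtrsim\Lambda^{-2}$. If $\omega_3$ is close to $\alpha\rho$, then either $j=1$ and $|\eta_*/l_*|<c_1$, or $j=2$, $\mu=1/4$ and $l_*=0$. In both cases one velocity vanishes, and the other two satisfy $|v|\gtrsim\Lambda^{-2}|\eta|$. Hence $|\na\Phi|\gtrsim\Lambda^{-2}d_0$.
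\end{proof}

\subsection{Energy estimates on the zero modes}

We prove Proposition \ref{B}. Let $a=(a_+,a_-,a_0)$. Put $\varrho=e^{\nu t/4}$ for $|\xi|\ge1$, and $\varrho=1$ for $|\xi|<1$. Every nonvanishing interaction has an input with $l\ne0$, so $\varrho_3\le\varrho_1\varrho_2$. If $|\xi_3|<1$, both inputs have $l\ne0$ and $\varrho_3=e^{-\nu t/2}\varrho_1\varrho_2$. Set
\[
\mathsf n_\Lambda=\min(\Lambda,\nu^{-1/10}),\qquad\tau_\Lambda=(\nu\Lambda^2\mathsf n_\Lambda)^{-1}.
\]
For intervals $J\subset[0,t^*]$, with $\varrho$ evaluated at the left endpoint, define
\begin{gather*}
\mathsf M=\sup_{|J|\le1/\nu}\big\|1_{|\xi|\le R}\,\varrho\|a\|_{V^p(J)}\big\|_{\mathcal M},\qquad
\mathsf X=\sup_{\Lambda\ge1}\sup_{|J|\le\tau_\Lambda}\Lambda^{N-2}\big\|p_\Lambda\varrho\|a\|_{V^p(J)}\big\|_{L^2},\\
\mathsf E=\sup_{\Lambda\ge2}\sup_t\Lambda^{N-2}e^{\nu t/4}\|P_\Lambda Z_0\|_{L^2},\qquad\mathsf S=\epsilon+\mathsf M+\mathsf X+\mathsf E .
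\end{gather*}
The factor $\nu^{-1/2}\mathsf A$ is at most $\nu^{-13/24}$ if $\mu\ne1/8$, and at most $\nu^{-9/16}$ if $\mu=1/8$. Also $11/20+\vartheta<5/9$. So we can fix $\kappa$ such that
\begin{equation}\label{room}
R^C\nu^{-\vartheta}\big(\nu^{-1/2}\mathsf A+\nu^{-11/20}\big)\lesssim\nu^{-\gamma}
\end{equation}
for the exponents $C$ occurring below. Then take $N\ge3+2/\kappa$, so that $R^{3-N}\le\nu^2$.

\paragraph{Estimate of $\mathsf M$.}
The initial contribution is $O(\epsilon)$. This is the only use of the $L^1$ norm, through $\|\hat Z_0\|_{\mathcal M}\le\|\hat Z_0\|_{L^\infty}$. For transversal $\mu$ the $L^2$ norm suffices. The force contributes $O(\epsilon^2\nu^{-1/3}/\mm(\nu^{1/2}))=O(\epsilon^2\nu^{-13/24})$.

Consider a time interval of length $1/\nu$. Terms with an input above $R$ are estimated in absolute value, and contribute $O(\nu^{-5/4}R^{3-N}\mathsf S^2)$. For the others, \eqref{young}, Lemma \ref{osc}(4) and \eqref{M2} give a contribution $\lessapprox\nu^{-1/2-\vartheta}\mathsf A\mathsf M^2$. We sum over successive intervals in Duhamel's formula. The sum is geometric, by dissipation if $|\xi_3|\ge1$ and by the factor $e^{-\nu t/2}$ otherwise. Thus
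\begin{equation}\label{Mest}
\mathsf M\lesssim\epsilon+\nu^{-\gamma}\mathsf S^2 .
\end{equation}

\paragraph{Estimate of $\mathsf X$.}
The term $\Lambda=1$ is bounded by $\mathsf M$. For $\Lambda\ge2$, apply Duhamel's formula from the left endpoint of $J$. The linear term is controlled by $\mathsf E$, and the force contributes $O(\epsilon^2\nu^{-1/3})$. If both inputs exceed $R$, the convolution of absolute values has weighted $L^2$ norm $O(\Lambda R^{3-N}\mathsf S^2)$. Its integral over a time $(\nu\Lambda^2)^{-1}$ is $O(\mathsf S^2)$.

In the remaining terms, estimate the smaller input by $\mathsf M$ and the larger by $\mathsf X$. The interval $J$ is covered by $\lessapprox1$ intervals of the length allowed for the larger input. By Lemmas \ref{osc}(4) and \ref{tri}, the coefficient of $\mathsf S^2$ is $\lessapprox\nu^{-1/2-\vartheta}\mathsf A$, except for scattering with $\Lambda\ge R^{C_2}$. There $|m|\lesssim R$, so we also have the trivial bound $\lessapprox\tau_\Lambda$. Now
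\[
\min\big(\tau_\Lambda,\tau_\Lambda^{1/2}\Lambda^{3/2}\big)\le
\begin{cases}\nu^{-1/2},&\mathsf n_\Lambda=\Lambda,\\
(\tau_\Lambda\Lambda^2)^{3/5}=\nu^{-27/50},&\mathsf n_\Lambda=\nu^{-1/10}.\end{cases}
\]
By \eqref{room},
\begin{equation}\label{Xest}
\mathsf X\lesssim\mathsf M+\mathsf E+\nu^{-\gamma}\mathsf S^2 .
\end{equation}

\paragraph{Estimate of $\mathsf E$.}
The quantity $E_\Lambda=\Lambda^{2N-4}e^{\nu t/2}\|P_\Lambda Z_0\|^2$ satisfies $E_\Lambda'+c\nu\Lambda^2E_\Lambda\le\mathcal N_\Lambda$, where $\mathcal N_\Lambda$ collects the cubic terms and the force. It suffices to bound $|\int\mathcal N_\Lambda dt|$ on intervals of length at most $(\nu\Lambda^2)^{-1}$. The force and the terms with two inputs above $R$ are treated as before. For the others, split into $O(\mathsf n_\Lambda)$ intervals of length at most $\tau_\Lambda$ and use \eqref{young}. A trilinear estimate with constant $\Gamma$ then yields
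\[
\Big|\int\mathcal N_\Lambda dt\Big|\lessapprox\nu^{-1/2-\vartheta}\,\mathsf n_\Lambda^{1/2}\,\Lambda^{-1}\Gamma\,\mathsf S^3 .
\]
By Lemma \ref{tri} and \eqref{room} this is $O(\nu^{-\gamma}\mathsf S^3)$, again except for scattering with $\Lambda\ge R^{C_2}$.

That term has a cancellation. The form of $g$ shows that the part of $\Pi_0Z_0$ with $|\xi|\le R$ satisfies $(\beta U^1,\alpha\Theta)=\na_{y,z}\Upsilon$ for a real function $\Upsilon$. Let $\mathsf u_\sigma$ denote the $(U^2,U^3)$ components of $\Pi_\sigma\hat Z_0$. By \eqref{eig}, the scattering term is a real multiple of
\[
\operatorname{Re}\sum_{l_1,l_3}\iint i\sigma\frac{p_\Lambda(\xi_3)^2}{\omega(\xi_3)}\,\widehat{\na^2\Upsilon}(\xi_3-\xi_1)\big[\mathsf u_\sigma(\xi_1),\overline{\mathsf u_\sigma(\xi_3)}\big]\,d\eta_1d\eta_3 .
\]
Exchanging $\xi_1$ and $\xi_3$ conjugates the bilinear expression. So $p_\Lambda^2/\omega$ may be replaced by half the difference of its values at $\xi_3$ and $\xi_1$, which is $O(R/\Lambda)$. The new symbol satisfies \eqref{null0} with this extra factor. The proof of Lemma \ref{tri}(2) then gives $\Gamma\lessapprox\Lambda^{1/2}$. Therefore
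\begin{equation}\label{Eest}
\mathsf E^2\lesssim\epsilon^2+\nu^{-\gamma}\mathsf S^3 .
\end{equation}
For small $\delta$, \eqref{Mest}--\eqref{Eest} and continuity give $\mathsf S\lesssim\epsilon$. This proves Proposition \ref{B} and completes the proof of Theorem \ref{stab}. \qed

\section{The nonlinear instability}\label{s5}

In this section $\mu<1/4$. We perturb an explicit $z$-independent solution by a very small pair of waves with large vertical wave number.

\subsection{Choice of the triad}

Given $s_0\in\R$ and an integer $k_0\ge1$, put
\[
s_k(\tau)=s_0-k\tau,\qquad F_k(\tau)=f(s_k)+f(s_{k+k_0})-1\qquad(k\in\Z).
\]

\begin{lem}\label{choice}
There are $s_0$, $k_0$, $k_a\in\Z$ and $\tau_*>0$ such that $F_{k_a}$ has a zero of order $r\ge2$ at $\tau_*$, and all other zeros of the $F_k$ in $[0,\tau_*]$ have order less than $r$. If $\mu<1/8$ and $\varsigma(\mu)\in\mathbb Q$, one can take $r=3$.
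\end{lem}

\begin{proof}
In general take $k_0=1$ and $s_0>0$ with $f(s_0)=1-\rho$. Then $F_0$ has a double zero at $\tau=s_0$. At any multiple zero with $\tau\ge0$ we have $kf'(s_k)+(k+1)f'(s_{k+1})=0$, so $s_k\ge0\ge s_{k+1}$. Since $\mathcal C$ is compact and avoids the origin, $\tau\sim1$ and $|k|\lesssim1$. There are thus finitely many multiple zeros, and we take the earliest. Two cannot occur at the same time. Their indices would be $j-1$ and $j$ with $s_j=0$, and the derivative conditions would force both $j=1$ and $j=-1$.

Now let $\varsigma=k_b/k_a$ in lowest terms, with $0<k_a<k_b$, and put $k_0=k_b-k_a$. Take the inflection point $(s_a,s_b)$ of $\mathcal C$ with $s_a>0>s_b$ and $k_af'(s_a)+k_bf'(s_b)=0$. Put $\tau_*=(s_a-s_b)/k_0$ and $s_0=s_a+k_a\tau_*$. Then $F_{k_a}$ has a triple zero at $\tau_*$. At any zero of order at least three, $(|k|,|k+k_0|)$ is an integer multiple of $(k_a,k_b)$ or $(k_b,k_a)$. Since $k_0<k_a+k_b$, this forces $k=k_a$ or $k=-k_b$. In the first case the inflection point is unique. In the second, $F_k'>0$ for $\tau\ge0$.
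\end{proof}

Write $k_b=k_a+k_0$. Let $s_a,s_b$ be the values of $s_{k_a},s_{k_b}$ at $\tau_*$, and let $f_a=f(s_a)$, $f_b=f(s_b)$. Then
\begin{equation}\label{nz}
f_a+f_b=1,\qquad(f_a-f_b)(1+s_as_b)\ne0 .
\end{equation}
Indeed $s_a\ne s_b$, and $s_a=-s_b$ would give $F_{k_a}'(\tau_*)\ne0$. Also $s_as_b=-1$ would give $f_a^2+f_b^2=1+\mu>1$.

Set
\[
l=\lceil\nu^{-1/3}\rceil,\quad\eta_0=s_0l,\quad t_*=\tau_*l,\quad\ell=l^{r/(r+1)},\quad K=\log l,\quad\varepsilon=\frac K{l\ell}.
\]
Then $\varepsilon\lesssim\nu^{\gamma_*}|\log\nu|$. Fix $\varphi\in C_c^\infty(-2,2)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. Define $\hat\varphi_t(\eta)=e^{-D(t,(k_0,\eta,0))}\hat\varphi(\eta)$. Then
\[
Z^p=2\varepsilon\operatorname{Re}\big(e^{ik_0x}\varphi_t(y)\big)\,(0,0,\cos\alpha t,\sin\alpha t)
\]
is an exact solution of the nonlinear system, because its velocity is vertical and it does not depend on $z$. We take $Z_\ini=Z^p(0)+W_\ini$, where $W_\ini$ is real, has vertical wave numbers $\pm l$, and is chosen below.

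Put $N'=N/2+4$ and $W=Z-Z^p$. We assume, for a contradiction, that
\begin{equation}\label{hyp}
\|Z(t)\|_{H^{N'}}\le1
\end{equation}
for all $t\le t_*$ in the lifespan. In particular the solution exists up to $t_*$.

\subsection{Reduction to a two-wave system}

\paragraph{Step 1: the size of $W$.}
The solution is $2\pi/l$-periodic in $z$. By \eqref{hyp}, its part with zero $z$-average has $H^j$ norm $O(l^{j-N'})$ for $j\le N'$. This part exerts a force on the $z$-average. The force and its $\na_L$ derivative are $O(l^{4-2N'})$ in $L^2$.

The averaged horizontal velocity solves the two-dimensional Navier--Stokes system near Couette flow with this force, since the Coriolis term is a gradient. Its vorticity is transported and diffused, so it is $O(l^{5-2N'})$ in $L^2$. The averaged $U^2$ has no zero mode, so it obeys the same bound. The energy estimate now bounds the averaged horizontal velocity by $O(l^{6-2N'})$. Since $|\na_LZ^p|\le1$, the energy estimate for the last two components of the average of $W$ gives $O(l^{7-2N'})$. Hence
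\begin{equation}\label{Wsmall}
\|W(t)\|_{L^2}\lesssim l^{-N'},\qquad t\le t_* .
\end{equation}

\paragraph{Step 2: localization in frequency.}
Let $w=\hat W(t,k,\eta,l)$ for $k\in k_a+k_0\Z$. Choose $\kappa>0$ small in terms of $r$, and then $M$ large in terms of $\kappa$ and $N$. With $j(k)=\operatorname{dist}(k,\{k_a,k_b\})/k_0$, set
\[
\varpi=l^{-\kappa j(k)}\la l^{-\kappa}(\eta-\eta_0)\ra^{-M},\qquad\Omega=\{j(k)\le M,\ |\eta-\eta_0|\le l^{2\kappa}\}.
\]
Outside $\Omega$ we have $\varpi\le l^{-\kappa M}$. On $\Omega$, $k$ is bounded and $|\zeta|\sim l$. Define
\[
A_\sigma=1_\Omega\,\varpi\,e^{-i\sigma\phi}\la w,e_\sigma\ra,\qquad\phi=\alpha\int_{t_*}^tf\Big(\frac{\eta-kt'}l\Big)dt',
\]
with $e_\sigma$ evaluated at $(0,\eta-kt,l)$. By incompressibility, $A=(A_+,A_-,A_0)$ determines $w$ on $\Omega$, and $|A|\sim\varpi|w|$ there. Equation \eqref{fourier} becomes
\begin{equation}\label{Aeq}
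\p_tA=\mathcal DA+\mathcal KA+h .
\end{equation}

The multiplier $\mathcal D$ collects the viscosity, the terms $\p_te_\sigma$, and the errors from putting $k=0$ in the linear symbols. It is $O(1/l)$, and so is $\p_\eta\mathcal D$.

The operator $\mathcal K$ is the coupling to $Z^p$ within $\Omega$. It is a finite sum of integral operators from $(k',\sigma')$ to $(k,\sigma)$, with $k'=k\pm k_0$, whose kernels are
\begin{equation}\label{ker}
\varepsilon l\,\mathsf c(t,\eta,\eta')\,e^{i(\pm\alpha t+\sigma'\phi(k',\eta')-\sigma\phi(k,\eta))}\,\hat\varphi(\eta-\eta')\,\frac{\varpi(k,\eta)}{\varpi(k',\eta')}.
\end{equation}
Here $\mathsf c$ is bounded and its first derivatives are $O(1/l)$. The ratio of weights is $O(l^\kappa\la\eta-\eta'\ra^M)$. If $\{k,k'\}=\{k_a,k_b\}$, it equals $1+O(l^{-\kappa}\la\eta-\eta'\ra^{M+1})$.

The term $h$ contains the inputs from outside $\Omega$ and the terms quadratic in $W$. The former are $O(l^{1-\kappa M})$ in $L^2$. The latter are in divergence form, so they are $O(l^{1-2N'})$ pointwise on $\Omega$ by \eqref{Wsmall}. Thus
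\begin{equation}\label{h}
\int_0^{t_*}\|h\|_{L^2}dt\lesssim l^{-N-4}.
\end{equation}

At $\eta=\eta'=\eta_0$, the time derivative of the phase in \eqref{ker} is a function of $\tau=t/l$. It is either bounded away from zero or equal to $\pm\alpha F_{\min(k,k')}(\tau)$. On $\Omega$ it differs from this function by $O(l^{2\kappa-1})$ in $C^r_\tau$. Write $\mathcal K=\mathcal K_1+\mathcal K_2$, where $\mathcal K_1$ consists of the four terms belonging to $F_{k_a}$.

In $\mathcal K_2$ all zeros have order at most $r-1$, by Lemma \ref{choice}. Apply Lemma \ref{osc}(2) with exponent $r-1/2$, absorbing $\mathsf c$ by \eqref{young}. The time primitives of the kernels of $\mathcal K_2$ then have $p$-variation
\begin{equation}\label{K2}
O\big(l^{-c_0}\la\eta-\eta'\ra^{-2}\big)\quad\text{on }[0,t_*],
\end{equation}
where $c_0>0$ depends only on $r$.

\paragraph{Step 3: before the resonance.}
Let $\Delta=\ell\,l^{\kappa/2}$ and $t_0=t_*-\Delta$. For $t\le t_0$ with $t/l$ near $\tau_*$, the phase derivatives in $\mathcal K_1$ have modulus $\gtrsim(\Delta/l)^r\ge l^\kappa/\ell$. Their other zeros have order less than $r$. By the second statement of Lemma \ref{osc}(2), $\mathcal K_1$ satisfies \eqref{K2} on $[0,t_0]$ with $Kl^{-\kappa/7}$ in place of $l^{-c_0}$.

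Let $S_0(t)$ be the multiplier solving $\p_tS_0=\mathcal DS_0$, $S_0(0)=1$. Both $S_0$ and $S_0^{-1}$ are bounded and have bounded variation in time. Apply \eqref{young} to Duhamel's formula in $L^2_{k,\eta}V^p([0,t_0])$. For some $c>0$ we get
\begin{equation}\label{pre}
\|A(t_0)-S_0(t_0)A(0)\|_{L^2}\lesssim l^{-c}\|A(0)\|_{L^2}+l^{-N-4}.
\end{equation}

\paragraph{Step 4: near the resonance.}
On $[t_0,t_*]$ define $\mathcal H$ from $\mathcal K_1$ as follows. Freeze $\mathsf c$ at $(t_*,\eta_0,\eta_0)$, freeze the phases at $\eta=\eta'=\eta_0$, and drop the weights and the cutoff in $\eta$. Freezing and dropping the weights produce an operator error whose time integral is
\[
O\big(\varepsilon l\Delta\,(l^{-\kappa}+l^{2\kappa-1}\Delta)\big)=O(Kl^{-\kappa/2}).
\]
Dropping the cutoff produces a source satisfying \eqref{h}, because $|A|\lesssim\varpi|w|$ and $\hat\varphi$ decays rapidly.

By \eqref{K2}, $G=\int_{t_0}^t\mathcal K_2$ has norm $O(l^{-c_0})$ on $L^2$. Substituting $\tilde A=(1-G)A$ removes $\mathcal K_2$, up to an operator whose time integral is $O(l^{-c_0}\varepsilon l^{1+\kappa}\Delta)$. Also $\int_{t_0}^{t_*}\|\mathcal D\|dt\lesssim\Delta/l$. For small $\kappa$ we obtain
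\begin{equation}\label{red}
\p_t\tilde A=(\mathcal H+\mathcal H')\tilde A+\tilde h,\qquad\int_{t_0}^{t_*}\|\mathcal H'\|dt\lesssim l^{-c},\qquad\int_{t_0}^{t_*}\|\tilde h\|_{L^2}dt\lesssim l^{-N-4}.
\end{equation}

\subsection{Growth of the two-wave system}

The operator $\mathcal H$ acts only on the two pairs $(A_a,A_b)=(A_\pm(k_a),A_\mp(k_b))$. After inverting the Fourier transform in $\eta$, it gives for each $y$ the system
\begin{equation}\label{model}
\dot A_a=\varepsilon l\,\mathsf c_a\varphi(y)e^{\mp i\mathsf p}A_b,\qquad
\dot A_b=\varepsilon l\,\mathsf c_b\varphi(y)e^{\pm i\mathsf p}A_a,\qquad\dot{\mathsf p}=\alpha F_{k_a}(t/l).
\end{equation}
To find the coefficients, insert \eqref{eig} in the two transport terms. The component of $Z^p$ that oscillates like $e^{\pm i\alpha t}$ is parallel to $(0,0,1,\mp i)$. Up to a common positive factor, $\mathsf c_a=-iX_a$ and $\mathsf c_b=-iX_b$, where
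\[
X_a=1+s_as_b-\frac{\mu+s_as_b}{f_af_b}-s_a(s_a-s_b)\Big(1+\frac1{f_a}\Big)
\]
and $X_b$ is obtained by exchanging $a$ and $b$. Since $f_a+f_b=1$ and $s_a^2=(f_a^2-\mu)/(1-f_a^2)$,
\[
X_a=\frac{(f_b-f_a)(1+s_as_b)}{f_b},\qquad X_b=\frac{(f_a-f_b)(1+s_as_b)}{f_a}.
\]
Hence $\mathsf c_a\mathsf c_b>0$ by \eqref{nz}.

\begin{lem}\label{grow}
Let $S(t,t';y)$ be the propagator of \eqref{model}. There is a nondecreasing function $\mathsf g$ with $\mathsf g(t_0)=1$ and $\mathsf g(t_*)\ge\exp(cK^{1+1/r})$ such that, for $t_0\le t'\le t\le t_*$,
\[
\sup_y|S(t,t';y)|\lesssim K^4\frac{\mathsf g(t)}{\mathsf g(t')},\qquad|S(t_*,t_0;y)|\gtrsim K^{-2}\mathsf g(t_*)\quad\text{for }|y|\le1 .
\]
\end{lem}

\begin{proof}
Put $\Gamma_0=\varepsilon l\sqrt{\mathsf c_a\mathsf c_b}\sim K/\ell$, $\Gamma=\Gamma_0\varphi(y)$ and $\mathsf d=|\dot{\mathsf p}|/2\sim((t_*-t)/l)^r$. The function $\mathsf d$ decreases on $[t_0,t_*]$. Rescale the unknowns by constants, multiply them by $e^{\pm i\mathsf p/2}$, and relabel them if necessary. The system becomes
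\[
\dot B_1=i\mathsf dB_1+\Gamma B_2,\qquad\dot B_2=-i\mathsf dB_2+\Gamma B_1.
\]
Then $X=(1+i)B_1+(1-i)B_2$ and $Y=(1-i)B_1+(1+i)B_2$ satisfy
\[
\dot X=(\Gamma-\mathsf d)Y,\qquad\dot Y=(\Gamma+\mathsf d)X .
\]
The interval where $\mathsf d\le2\Gamma_0$ has length $\sim\ell K^{1/r}$, so the integral of $\Gamma_0$ over it is $O(K^2)$.

While $\mathsf d\ge\Gamma$, the quantity $|X|^2+\frac{\mathsf d-\Gamma}{\mathsf d+\Gamma}|Y|^2$ is nonincreasing. It controls $X$, and it controls $Y$ while $\mathsf d\ge2\Gamma_0$. Afterwards we integrate the equation for $Y$. So the propagator is $O(K^2)$ in this regime. Its determinant is one, so its inverse is $O(K^2)$ as well.

When $\mathsf d\le\Gamma$, the coefficients are nonnegative and increase with $\Gamma$. The propagator is then dominated entrywise by the one for $\Gamma_0$. Let $(X_0,Y_0)$ be the solution for $\Gamma_0$ that equals $(1,1)$ when $\mathsf d=\Gamma_0$. Put $\mathsf g=(X_0+Y_0)/2$ after that time, and $\mathsf g=1$ before it. Both components increase, so the equations give $X_0\lesssim K^2Y_0$ and $Y_0\lesssim K^2X_0$. By positivity, the entries of the propagator from $t'$ to $t$ are at most
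\[
\frac{\max(X_0,Y_0)(t)}{\min(X_0,Y_0)(t')}\lesssim K^2\frac{\mathsf g(t)}{\mathsf g(t')}.
\]
Composing the two regimes proves both estimates. Finally $\dot{\mathsf g}\ge(\Gamma_0-\mathsf d)_+\mathsf g$, and $\int(\Gamma_0-\mathsf d)_+dt\gtrsim K^{1+1/r}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inst}]
Choose a unit vector $\mathbf v$, in the components of the first pair, at which the norm of $S(t_*,t_0;0)$ is attained. Fix a nonzero $\varphi_1\in C_c^\infty(-1,1)$. Define $W_\ini$, with $w(0)$ supported in $\Omega$, by
\[
A(0)=l^{-N-3}\,\varphi\big(l^{-\kappa}(\eta-\eta_0)\big)\,\hat\varphi_1(\eta-\eta_0)\,S_0(t_0)^{-1}\mathbf v .
\]
On its support $\varpi\sim1$ and $|\xi|\sim l$. The $\eta$ derivatives of $\varpi$, $\phi$, $e_\sigma$ and $S_0^{-1}$ are bounded there. Hence $\|\la y\ra W_\ini\|_{H^N}\lesssim l^{-3}\le\varepsilon$. So $Z_\ini$ has size $O(\varepsilon)$ in $H^N\cap W^{N,1}$. It is smooth, its velocity is divergence free, and its mean in $(x,z)$ vanishes.

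By \eqref{pre},
\[
\tilde A(t_0)=A(t_0)=l^{-N-3}\big(\hat\varphi_1(\eta-\eta_0)\mathbf v+O_{L^2}(l^{-c})\big).
\]
The leading term is supported in $|y|\le1$. The full propagator of $\mathcal H$ obeys the upper bound of Lemma \ref{grow}, since it is the identity on the other components. Apply Duhamel's formula to \eqref{red}, and Gronwall's inequality to $\|\tilde A\|_{L^2}/\mathsf g$. This gives
\[
\|\tilde A(t_*)\|_{L^2}\ge l^{-N-3}\,\mathsf g(t_*)\big(cK^{-2}-CK^8l^{-c}\big).
\]
Since $K=\log l$ and $\mathsf g(t_*)\ge\exp(cK^{1+1/r})$, the right side tends to infinity as $\nu\to0$. This contradicts \eqref{Wsmall}. Hence \eqref{hyp} fails at some $t\le t_*\lesssim\nu^{-1/3}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGM} J. Bedrossian, P. Germain, N. Masmoudi, On the stability threshold for the 3D Couette flow in Sobolev regularity, \emph{Ann. of Math.} 185 (2017), 541--608.
\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
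\bibitem{CG} K. Chouk, M. Gubinelli, Nonlinear PDEs with modulated dispersion I: Nonlinear Schr\"odinger equations, arXiv:1303.0822.
\bibitem{CDW1} M. Coti Zelati, A. Del Zotto, K. Widmayer, Stability of viscous three-dimensional stratified Couette flow via dispersion and mixing, arXiv preprint, 2024.
\bibitem{CDW2} M. Coti Zelati, A. Del Zotto, K. Widmayer, On the stability of viscous three-dimensional rotating Couette flow, arXiv:2501.17735.
\bibitem{DJOV} T. Dauxois, S. Joubaud, P. Odier, A. Venaille, Instabilities of internal gravity wave beams, \emph{Annu. Rev. Fluid Mech.} 50 (2018), 131--156.
\bibitem{DMX} A. Del Zotto, L. Melzi, H. Xiang, Extended stability timescales for the 2D3C rotating stratified Boussinesq equations, arXiv:2610.37013.
\bibitem{FT} C. Foias, R. Temam, Gevrey class regularity for the solutions of the Navier--Stokes equations, \emph{J. Funct. Anal.} 87 (1989), 359--369.
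\bibitem{HLSX} W. Huang, Z. Luo, Y. Sun, X. Xu, Stability threshold for 3D Boussinesq equations with rotation near the Couette flow and stratified temperature, arXiv:2602.10591.
\bibitem{HLSWX} W. Huang, Z. Luo, Y. Sun, J. Wu, X. Xu, Stability for 3D rotating Boussinesq equations near the Couette flow and stratified temperature, arXiv:2611.00964.
\bibitem{IKT} A. D. Ionescu, C. E. Kenig, D. Tataru, Global well-posedness of the KP-I initial-value problem in the energy space, \emph{Invent. Math.} 173 (2008), 265--304.
\bibitem{LSWWZ} M. Li, C. Sun, C. Wang, D. Wei, Z. Zhang, Transition threshold for the Navier--Stokes--Coriolis system at high Reynolds numbers, arXiv:2511.21294.
\bibitem{VY} J. Vanneste, I. Yavneh, Exponentially small inertia--gravity waves and the breakdown of quasigeostrophic balance, \emph{J. Atmos. Sci.} 61 (2004), 211--223.
\bibitem{WZ} D. Wei, Z. Zhang, Transition threshold for the 3D Couette flow in Sobolev space, \emph{Comm. Pure Appl. Math.} 74 (2021), 2398--2479.
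\bibitem{Yao1} Y. Yao, Stability of 3D stratified plane Couette flow: wave-shear coupled lift-up and potential vorticity, arXiv:2609.33960.
\bibitem{Yao2} Y. Yao, PV-wave decomposition and combined wave effects for stratified Couette flows, arXiv:2609.33961.
\bibitem{Young} L. C. Young, An inequality of the H\"older type, connected with Stieltjes integration, \emph{Acta Math.} 67 (1936), 251--282.
\end{thebibliography}

\end{document}
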